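\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pf}{\textbf{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title[The Horowitz-Myers conjecture in arbitrary dimension]{The Horowitz-Myers inequality and its rigidity in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
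\begin{abstract}
We prove the Horowitz-Myers mass inequality in every dimension $n \geq 3$, and we show that equality holds only for quotients of the Horowitz-Myers metric. The torus at infinity may be any flat torus, and the manifold may have further complete ends. The only topological assumption is that the loops at infinity which are contractible in the manifold form a group of rank at most two.
\end{abstract}
\maketitle

\section{Introduction}

Consider complete $n$-manifolds with scalar curvature at least $-n(n-1)$ which are asymptotically locally hyperbolic, with a given flat torus at infinity. Horowitz and Myers \cite{HM} conjectured that the least mass in this class is attained by a time slice of the AdS soliton. Partial results were obtained in \cite{BCHMN}, \cite{GSW}, and \cite{Woolgar}.

Brendle and Hung \cite{BH1} proved the conjectured inequality for $3 \leq n \leq 7$, under the assumption that a projection from the torus at infinity to $T^{n-2}$ extends over the manifold. In \cite{BH2}, they settled the equality case in the same dimensions and under the same assumption. That paper also requires a rectangular torus and a smooth expansion of the metric at order $r^{-n}$.

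Here we prove the inequality and the rigidity statement in all dimensions, under weaker topological and asymptotic assumptions than those of \cite{BH2}. We first fix the terminology.

\begin{definition}
Let $(s,\phi)$ be polar coordinates on $\R^2$, and let $\Upsilon = \cosh^{2/n}(\frac{ns}{2})$. The Horowitz-Myers metric on $\R^2 \times \R^{n-2}$ is
\[g_{\rm HM} = ds^2 + \frac{4}{n^2} \, \Upsilon^2 \tanh^2 \Big( \frac{ns}{2} \Big) \, d\phi^2 + \Upsilon^2 \, |dx|^2.\]
The substitution $r = 2^{-2/n} e^s$ gives the form used in \cite{BH2}.
\end{definition}

\begin{definition}
Let $(T,\gamma)$ be a flat torus of dimension $n-1$, and let $\bar g = r^{-2} dr^2 + r^2 \gamma$. A toroidal end of $(M,g)$ is a closed domain $\cE \subset M$, identified with $[r_0,\infty) \times T$, on which $r^\tau (g - \bar g)$ is bounded in $C^{2,\alpha}(\bar g)$ for some $\tau > \frac n2$ and $\alpha \in (0,1)$. For a symmetric $(0,2)$-tensor $e$ on $\cE$, we put $e_{00} = e(r\partial_r,r\partial_r)$ and
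\[F_\rho(e) = \rho^n \int_{\{\rho\} \times T} \big( (n-1) \, e_{00} - r\partial_r (\tr_{\bar g} e - e_{00}) \big) \, d\vol_\gamma.\]
The mass of $\cE$ is $m(g) = \lim_{\rho \to \infty} F_\rho(g - \bar g)$.
\end{definition}

This is the mass of \cite{CH}. If $R \geq -n(n-1)$, the limit exists in $(-\infty,\infty]$; see Section \ref{sec.mass}. For the metrics considered in \cite{BH2}, it equals $n \int_T \tr_\gamma Q$.

\begin{theorem}
\label{main}
Let $n \geq 3$. Let $(M,g)$ be a complete, connected Riemannian $n$-manifold with $R \geq -n(n-1)$, and let $\cE$ be a toroidal end of $M$. Assume that the kernel $\cK$ of $\pi_1(T) \to \pi_1(M)$ has rank at most $2$. Let $\sigma$ be the length of a shortest closed geodesic in $(T,\gamma)$ representing a non-zero element of $\cK$, with $\sigma = \infty$ if $\cK = 0$. Then
\begin{equation}
\label{mass.inequality}
m(g) \geq -\Big( \frac{4\pi}{n\sigma} \Big)^n \vol(T,\gamma).
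\end{equation}
If $\cK \neq 0$ and equality holds, then $(M,g)$ is isometric to a quotient of $(\R^2 \times \R^{n-2},g_{\rm HM})$ by a group $\Z^{n-2}$ which acts on $\R^2$ by rotations and on $\R^{n-2}$ as a lattice of translations.
\end{theorem}

Each of these quotients attains equality in its standard coordinates. The hypotheses of Theorem 1.2 in \cite{BH2} give $\operatorname{rank} \cK \leq 1$, $\sigma \geq 2\pi b_0$, and $m(g) \leq -(\frac{2}{nb_0})^n \vol(T,\gamma)$. Thus Theorem \ref{main} contains that result. For $\cK = 0$, the inequality reads $m(g) \geq 0$; see \cite{CGNP} and \cite{GT} for earlier results of this kind.

\begin{remark}
For $n=3$, the assumption on $\cK$ is vacuous. For $n \geq 4$, we do not know whether (\ref{mass.inequality}) holds when $\cK$ has rank at least $3$. The conjecture with no topological assumption at all is therefore not settled here.
\end{remark}

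We deduce (\ref{mass.inequality}) from the following systolic inequality. Brendle and Hung \cite{BH1} proved an inequality of this form for compact $M$ and $n \leq 7$, assuming that $n-2$ of the maps $\theta_a$ extend. Chow \cite{Chow} has a related estimate for spin manifolds in all dimensions. There, $\inf H - (n-1)$ is bounded by the inverse square of a systole, which is too weak to control the mass.

\begin{theorem}
\label{systolic}
Let $n \geq 3$. Let $(M,g_M)$ be a connected, oriented Riemannian $n$-manifold with non-empty compact boundary. Suppose that $R \geq -n(n-1)$, and that the mean curvature of $\partial M$ is at least $H_0 > n-1$. Suppose that $\{\dist(\cdot,\partial M) \leq l\}$ is compact for some $l>0$ with $(n-1) \coth(\frac{nl}{2}) < H_0$. Let $\theta = (\theta_1,\dots,\theta_{n-1}): \partial M \to T^{n-1}$ be a smooth map of non-zero degree such that $\theta_3,\dots,\theta_{n-1}$ extend to $M$. Let $\sigma$ be the infimum of the lengths of those closed curves in $\partial M$ which are contractible in $M$ and have non-contractible image under $\theta$. Then $\sigma < \infty$ and
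\[2 \sigma^n \, (H_0 - (n-1)) < \Big( \frac{4\pi}{n} \Big)^n.\]
\end{theorem}

The proof of Theorem \ref{systolic} uses the dimension descent of Schoen and Yau \cite{SY}, with the weights introduced in \cite{BH1}. Singular sets are removed by a conformal blow-up, an approach developed by Bi, Hao, He, Shi, and Zhu \cite{BHHSZ}, Brendle and Wang \cite{BW}, and Bi and Zhu \cite{BZ}. From \cite{BW} we take the use of a weighted scalar curvature with negative effective dimension. From \cite{BZ} we take the use of $\mu$-bubbles in covering spaces, a transversality argument, and the cylindrical rate of the blow-up.

The sharp constant in Theorem \ref{systolic} needs an effective dimension close to $n$, and the scheme in \cite{BZ} allows this only for $n \leq 13$. Our main observation is that the effective dimension may vary from point to point. We carry two curvature inequalities through the descent and require only that one of them holds at each point.

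In Section \ref{sec.def}, we double $M$ and define the objects to which the descent applies. In Section \ref{sec.2D}, we treat dimension two by adapting the monotonicity formula of \cite{BH1}. Sections \ref{sec.factor} and \ref{sec.step} contain the inductive step. In Section \ref{sec.systolic}, we prove Theorem \ref{systolic}. Duality on a three-dimensional slice supplies the last slicing direction there, which is why rank $2$ is allowed.

In Section \ref{sec.mass}, we prove (\ref{mass.inequality}). In Section \ref{sec.static}, we show that a metric achieving equality is static, as Woolgar \cite{Woolgar} did under stronger assumptions. By varying the flat metric $\gamma$, we also show that certain fluxes at infinity vanish.

In Section \ref{sec.rigidity}, a Bochner-type identity turns this information into a splitting of $M$. The identity is in the spirit of Stern's formula \cite{Stern}. It replaces the null splitting theorem which Galloway, Surya, and Woolgar \cite{GSW} applied to static metrics under a convexity assumption at infinity. Unlike the rigidity proof in \cite{BH2}, this part of the argument involves no minimal hypersurfaces.

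\section{The doubled manifold and the notion of a dataset}
\label{sec.def}

In Sections \ref{sec.def}--\ref{sec.systolic}, we assume the hypotheses of Theorem \ref{systolic}. We denote by $\Theta_a$ the pull-back under $\theta_a$ of the volume form of $S^1$.

Fix real numbers $N > n$ and $H_2 < H_1 < H_0$ with $(N-1)\coth(\frac{Nl}{2}) < H_2$. We may take $N$ as close to $n$, and $H_1$ as close to $H_0$, as we wish. Put $\varepsilon_0 = \frac12 (N(N-1) - n(n-1))$. For $\Lambda \geq 0$, let
\[q(h) = \min \Big\{ \frac{N}{2(N-1)} \, \big( h^2 - (N-1)^2 \big), \; \frac{\Lambda}{2} + \frac{h^2}{4} \Big\}.\]
The solution of $h_*' = q(h_*)$ with $h_*(0) = H_2$ tends to $\infty$ at time $b = \int_{H_2}^\infty q(h)^{-1} dh$. As $\Lambda \to \infty$, we have $b \to \frac2N \operatorname{arccoth} \frac{H_2}{N-1} < l$. We fix $\Lambda$ so that $b < l$. We also fix $C_0$ so that
\[|q(ah) - a \, q(h)| \leq C_0 (1-a) \quad \text{for } a \in [0,1], \ h \in [0,H_1].\]

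Let $\omega_1$ be a smooth odd function which is concave on $[0,\infty)$ and equals $1$ precisely on $[1,\infty)$. Let $\delta \in (0,b)$ be so small that $h_* \leq H_1$ on $[0,\delta]$. We define
\[\omega(t) = \omega_1(t/\delta), \qquad P(t) = 2H_1 \, \omega'(t) + 2C_0 \, (1 - |\omega(t)|).\]
The function $P$ is even, and it is nonincreasing on $[0,\infty)$.

Let $\hat M$ be the double of $M$, let $\iota$ be the reflection, and let $t$ be the signed distance from $\partial M$. We first smooth the metric along $\partial M$ in a familiar way (compare \cite{Miao}).

\begin{lemma}
\label{double}
If $\delta$ is small, there is a smooth $\iota$-invariant metric $\hat g$ on $\hat M$ such that $t$ is $1$-Lipschitz and
\[R_{\hat g} + N(N-1) \geq P(t) + \varepsilon_0.\]
The projection from the collar $\{|t| \leq \delta\}$ to $\partial M$ is $(1+C\delta)$-Lipschitz, where $C$ depends only on $(M,g_M)$.
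\end{lemma}

\pf Write $g_M = dt^2 + \gamma_t$ near $\partial M$. Let $f$ be the function with $f' = \omega$ and $f(t) = |t|$ for $|t| \geq \delta$. We put $\hat g = dt^2 + \gamma_{f(t)}$ on the collar, and we keep $g_M$ elsewhere. On the collar,
\[R_{\hat g} = R_{g_M} + (1-\omega^2)(R_{\gamma} - R_{g_M}) + 2\omega' H.\]
Here $H$ is the mean curvature of the level sets of $t$ in $M$, and $R_{g_M}$, $R_\gamma$, $H$ are evaluated at distance $f(t) \in [0,\delta]$ from $\partial M$. For small $\delta$, this gives
\[R_{\hat g} + n(n-1) - P(t) \geq (H_0 - H_1) \, \omega' - C' (1-|\omega|),\]
with $C'$ independent of $\delta$. At points where $C'(1-|\omega|) > \varepsilon_0$, the product $\delta \omega'$ has a positive lower bound. Hence the right hand side is at least $-\varepsilon_0$ if $\delta$ is small. The other assertions are clear. \epf

For a metric $g$ and a function $\psi$ on a manifold of dimension $k$, we write
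\[S_\infty = R - 2\Delta\psi - |\nabla\psi|^2, \qquad S_N = S_\infty - \frac{|\nabla\psi|^2}{N-k}, \qquad S_{-1} = S_\infty + \frac{|\nabla\psi|^2}{k+1}.\]

\begin{definition}
\label{dataset}
Let $2 \leq k \leq n$, let $j \geq 0$ with $k-j \in \{2,3\}$, and let $\varepsilon > 0$. A $(k,j,\varepsilon)$-dataset is an oriented Riemannian $k$-manifold $(X,g)$ without boundary, not necessarily complete or connected, together with an immersion $i: X \to \hat M$, an isometric involution $\iota$ of $X$, a smooth function $\psi$, and a smooth map $x: X \to \R^j$. We write $t$ for $t \circ i$, and we require the following.
\begin{itemize}
\item[(i)] We have $g \geq i^*\hat g$ and $i \circ \iota = \iota \circ i$. Both $\psi$ and $x$ are $\iota$-invariant. Moreover, $0$ is a regular value of $t$, and $\iota$ fixes the hypersurface $E = \{t=0\}$ pointwise.
\item[(ii)] For some $l' \in (b,l)$, the pair $(t,x)$ is a proper map from $X$ to $(-l',l') \times (-1,1)^j$. Each component of $x$ satisfies $|\nabla x_a| \leq \varepsilon$.
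\item[(iii)] We have $\int_E \Theta \wedge x^*\eta \neq 0$, where $\eta$ is a compactly supported $j$-form on $(-1,1)^j$ with non-zero integral. Here $\Theta = \Theta_1 \wedge \Theta_2$ if $k-j=3$, and $\Theta$ is one of $\Theta_1,\Theta_2$ if $k-j=2$.
\item[(iv)] At each point, at least one of the following inequalities holds:
\begin{align}
S_N &\geq P(t) - N(N-1) + \varepsilon_0 - \varepsilon, \label{sharp} \\
S_{-1} &\geq P(t) + \Lambda + \varepsilon_0 - \varepsilon. \label{relaxed}
\end{align}
\end{itemize}
\end{definition}

By Stokes' theorem, (iii) does not depend on the choice of $\eta$. By (i), $E$ is totally geodesic and the normal derivative of $\psi$ vanishes along $E$.

\begin{lemma}
\label{start}
An $(n,n-3,\varepsilon)$-dataset exists for each $\varepsilon > 0$.
\end{lemma}

\pf Choose an extension $\vartheta: M \to T^{n-3}$ of $(\theta_3,\dots,\theta_{n-1})$ which is independent of $t$ near $\partial M$, and extend it to $\hat M$ by reflection. Fix $l' \in (b,l)$, and pull back the covering $\R^{n-3} \to T^{n-3}$ to $\{|t| < l'\}$. The derivative of $\vartheta$ is bounded on this set. So a small multiple $x$ of the lift of $\vartheta$ satisfies $|\nabla x_a| \leq \varepsilon$. Let $X$ be the subset where $x \in (-1,1)^{n-3}$, and let $\psi = 0$. The integral in (iii) is a non-zero multiple of $\deg \theta$, and (\ref{sharp}) follows from Lemma \ref{double}. \epf

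\section{Datasets of dimension two}
\label{sec.2D}

We need the following facts about parallel curves. They go back to Fiala and Hartman; see \cite[Chapter 4]{SST} and \cite[Section 2]{BH1}.

\begin{proposition}
\label{parallel}
Let $\Sigma$ be a compact, connected, oriented surface with connected boundary. Let $\Sigma_s = \{\dist(\cdot,\partial\Sigma) \leq s\}$ and $d = \max \dist(\cdot,\partial\Sigma)$. Then the area of $\Sigma_s$ is a Lipschitz function of $s \in [0,d]$. Moreover, there is a bounded function $L: (0,d) \to (0,\infty)$ with the following properties.
\begin{itemize}
\item The function $e^{-Cs} L(s)$ is nonincreasing for some constant $C$.
\item For almost every $s$, the boundary $\Gamma_s$ of $\Sigma \setminus \Sigma_s$ is piecewise smooth and has length $L(s)$. Furthermore, $\chi(\Sigma_s) \leq 0$ and $L'(s) \leq -\kappa(s)$, where $\kappa(s)$ is the total geodesic curvature of $\Gamma_s$ as the boundary of $\Sigma \setminus \Sigma_s$, including exterior angles.
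\end{itemize}
\end{proposition}

\begin{proposition}
\label{2D}
Suppose that a $(2,0,\varepsilon)$-dataset exists for some $\varepsilon \leq \varepsilon_0$. Then $\sigma < \infty$, and there is a number $d \in [\delta,l]$ such that
\[\sigma \Big( H_1 - (N-1) \tanh \frac{Nd}{2} \Big) \leq 2\pi \, (1+C\delta) \Big( \cosh \frac{N(d-\delta)}{2} \Big)^{-\frac{2(N-1)}{N}}.\]
\end{proposition}

\pf Let $K$ be the Gaussian curvature. Completing the square in $|\nabla\psi|$, we see that each of (\ref{sharp}) and (\ref{relaxed}) implies
\begin{equation}
\label{2D.pointwise}
K - \Delta\psi - h \, |\nabla\psi| + h^2 \geq \tfrac12 P(t) + q(h) \quad \text{for all } h \geq 0.
\end{equation}

Choose a component $\Gamma$ of $E$ with $\int_\Gamma \Theta \neq 0$, and consider the component of $X$ containing it. If $\Gamma$ does not separate this component, we pass to the infinite cyclic cover dual to $\Gamma$ and replace $\Gamma$ by a lift. Let $\Sigma$ be the closure of one side of $\Gamma$, and let $s$ denote the distance from $\Gamma$ in $\Sigma$. Since $|t| \leq s$, we have $P(t) \geq P(s)$, and the sets $\Sigma_s$ are compact for $s < l'$. There are two cases.

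\textit{Case 1: $\sup s > b$.} We put $h_1 = h_*$ on $[0,b)$. Proposition \ref{parallel} applies up to a distance slightly larger than $b$, after we cut $\Sigma$ beyond that distance and cap it off.

\textit{Case 2: $d := \sup s \leq b$.} Then $\Sigma$ is compact. Moreover, $d \geq \delta$, for otherwise $i(\Sigma)$ would lie in the collar and $\int_\Gamma \Theta$ would vanish. We put $h_1(s) = (N-1)\tanh \frac{N(d-s)}{2}$ on $[0,d]$.

In both cases, $h_1' = q(h_1)$, $h_1 \geq 0$, and $h_1 \leq H_1$ on $[0,\delta]$. Let $h = \omega h_1$. The definition of $P$ gives
\begin{equation}
\label{h.inequality}
\tfrac12 P + q(h) - h' \geq \omega' \, (H_1 - h_1) \geq 0.
\end{equation}
Define
\[I(s) = \int_{\Sigma_s} (K - \Delta\psi) - h(s) L(s).\]
Recall that $\Gamma$ is a geodesic along which $\psi$ has vanishing normal derivative. The Gauss-Bonnet theorem and the divergence theorem therefore give $I \leq \kappa + \int_{\Gamma_s} |\nabla\psi| - hL$ for almost every $s$. Using $L' \leq -\kappa$, (\ref{2D.pointwise}), and (\ref{h.inequality}), we obtain
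\[I' - hI \geq \int_{\Gamma_s} \big( K - \Delta\psi - h |\nabla\psi| + h^2 - h' \big) \geq \omega' \, (H_1 - h_1) \, L\]
almost everywhere. On compact intervals, $I$ is the sum of a nondecreasing function and a Lipschitz function. Also $I(0+) = 0$, since $h(0) = 0$. Hence we may integrate to get
\begin{equation}
\label{integrated}
e^{-\int_0^s h} \, I(s) \geq \int_0^s e^{-\int_0^{s'} h} \, \omega' \, (H_1 - h_1) \, L \, ds'.
\end{equation}

In Case 1, $L$ stays bounded away from $0$ as $s \to b$, while $h \to \infty$. Thus $I(s) \to -\infty$, which contradicts (\ref{integrated}).

In Case 2, $\limsup_{s \to d} I(s) \leq \int_\Sigma (K - \Delta\psi) = 2\pi\chi(\Sigma)$. The right hand side of (\ref{integrated}) is positive and nondecreasing, so $\Sigma$ is a disk. For almost every $s < \delta$, the set $i(\Sigma_s)$ lies in the collar. By Stokes' theorem, $\Theta$ has non-zero integral over some closed curve in $\Gamma_s$. The projection of this curve to $\partial M$ is contractible in $\hat M$. Folding $\hat M$ onto $M$ shows that it is contractible in $M$. Hence $\sigma \leq (1+C\delta) L(s)$. Now (\ref{integrated}) gives
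\[2\pi \, e^{-\int_\delta^d h_1} \geq (1+C\delta)^{-1} \, \sigma \, (H_1 - h_1(0)),\]
which is the assertion. \epf

\section{Construction of a conformal factor}
\label{sec.factor}

The next lemma requires only a bound for the Hausdorff dimension of the singular set. The quadratic term in (\ref{super}) comes from an argument of Hedberg \cite{Hedberg}.

\begin{lemma}
\label{factor}
Let $k \geq 7$, and let $\Sigma$ be a bounded $k$-dimensional submanifold of a Euclidean space with bounded mean curvature vector. Let $Z$ be a compact set with $\mathcal{H}^{k-5}(Z) = 0$, let $U$ be a neighborhood of $Z$, and let $B,\varepsilon > 0$. Then there are smooth functions $w \geq 0$ and $0 \leq f \leq 1$ on the Euclidean space with the following properties.
\begin{itemize}
\item We have $f = 1$ near $Z$ and $\operatorname{supp} f \subset U$.
\item We have $w \geq B$ on $\operatorname{supp} f$, and $|df|^2 \leq B^{-1} (1+w)$ everywhere.
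\item On $\Sigma$, we have
\begin{equation}
\label{super}
-\Delta_\Sigma w \geq B \, (w + w^2 + |\nabla^\Sigma w|) - \varepsilon.
\end{equation}
\end{itemize}
\end{lemma}

\pf Put $p = k-5$. We can cover $Z$ by finitely many open balls $B_{r_i}(y_i)$, each meeting $Z$, with $\sum r_i^p$ as small as we wish. We may assume that
\begin{equation}
\label{packing}
\sum \{ r_i^p : r_i \leq \rho, \ |y_i - y| \leq \rho \} \leq (2\rho)^p \quad \text{for all } y \text{ and } \rho.
\end{equation}
Indeed, if (\ref{packing}) fails, we replace the balls appearing in the sum by $B_{2\rho}(y)$. This decreases both $\sum r_i^p$ and the number of balls, so the process terminates.

We choose $J$ such covers one after another and call them layers. The integer $J$ will depend only on $k$ and $B$. We arrange that the closed doubled balls of the first layer lie in $U$, and that those of each later layer lie in the union of the balls of the preceding layer. We also arrange that, for each layer, the sum of $r_i^p$ over all later layers is at most the least value of $r_i^p$ in that layer.

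From now on, $i$ runs over all layers. Put $D_i(y) = (|y-y_i|^2 + r_i^2)^{1/2}$. Applying (\ref{packing}) to the first layer which contains a ball of radius at most $\rho$, we obtain
\[\sum \{r_i^p : D_i(y) \leq \rho\} \leq (2^p+1) \, \rho^p.\]
Let $w_0 = \sum r_i^p D_i^{-p-2}$ and $W = \sum r_i^p D_i^{-p-4}$. The terms of $w_0$ with $D_i \leq \rho$ contribute at most $\rho^2 W$. A dyadic decomposition shows that the others contribute at most $C_1 \rho^{-2}$, where $C_1 = C_1(k)$. Optimizing in $\rho$ gives $w_0^2 \leq 4C_1 W$.

Let $\beta = p+2 = k-3$. The bound for the mean curvature vector gives
\[-\Delta_\Sigma D_i^{-\beta} \geq \beta D_i^{-\beta-2} (k - \beta - 2 - C D_i) = \beta D_i^{-\beta-2} (1 - CD_i).\]
Since $\beta > 1$ and $|\nabla^\Sigma D_i| \leq 1$, it follows that
\[-\Delta_\Sigma D_i^{-\beta} \geq D_i^{-\beta-2} + B \, (D_i^{-\beta} + |\nabla^\Sigma D_i^{-\beta}|) - C_2,\]
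where $C_2$ does not depend on the balls. Put $a = (4C_1B)^{-1}$ and $w = aw_0$. Then $aW \geq Bw^2$. Hence (\ref{super}) holds if $\sum r_i^p$ is small.

On the closed doubled ball around $y_i$, we have $w \geq 5^{-\beta/2} a \, r_i^{-2}$. For the $\nu$-th layer, let $f_\nu$ be the maximum over its balls of $2 - r_i^{-1}|y-y_i|$, truncated to $[0,1]$. Then $|df_\nu|^2 \leq 5^{\beta/2} a^{-1} w$ almost everywhere. By the nesting of the layers, at most one $df_\nu$ is non-zero at almost every point. If $J$ is large and the radii are small, a mollification of $J^{-1} \sum_\nu f_\nu$ has the properties required of $f$. \epf

\section{The inductive step}
\label{sec.step}

\begin{proposition}
\label{step}
Let $k \geq 2$, $j \geq 0$, and $\varepsilon \leq \frac{1}{100}$. If a $(k+1,j+1,\varepsilon)$-dataset exists, then a $(k,j,4\varepsilon)$-dataset exists.
\end{proposition}

\pf Let $X$ be the given dataset. We write $x = (x',x_{j+1})$, and we use the maximum norm on $\R^j$. Fix $b < l''' < l'' < l'$.

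\textit{Step 1: A symmetric $\mu$-bubble.} We use the construction of \cite{Gromov} and \cite{Zhu}. Choose $c \in (\frac12,1)$ and $c_0 \in (-\frac12,\frac12)$ so that $\pm c$ and $c_0$ are regular values of $x_{j+1}$. The open set
\[O = \{|t| < l'', \ |x'| < \tfrac34, \ |x_{j+1}| < c\}\]
has compact closure. On $O$, we define $h = -a \tan(\frac{\pi x_{j+1}}{2c})$, where $a = \frac{2\pi\varepsilon}{c}$. Then $|\nabla h| \leq \frac14 (a^2 + h^2)$, so
\begin{equation}
\label{h.bound}
\tfrac12 h^2 - 2|\nabla h| \geq -8\pi^2\varepsilon^2 \geq -\varepsilon.
\end{equation}
Among sets $\Omega$ of locally finite perimeter which agree with $\Omega_0 = \{x_{j+1} < c_0\}$ outside $O$, we minimize
\[\mathcal{A}(\Omega) = \int_{\partial^*\Omega \cap \bar O} e^\psi - \int_O (1_\Omega - 1_{\Omega_0}) \, h \, e^\psi.\]
Near $\{x_{j+1} = \pm c\} \cap \bar O$, the level sets of $x_{j+1}$ have bounded weighted mean curvature, while $h \to \mp\infty$. By the divergence theorem, there is $c' < c$ such that replacing $\Omega$ by $(\Omega \cup \{x_{j+1} < -c'\}) \cap \{x_{j+1} < c'\}$ never increases $\mathcal{A}$. Hence a minimizer $\Omega$ exists with $\partial\Omega \subset \{|x_{j+1}| \leq c'\}$. Since
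\[\mathcal{A}(\Omega \cup \iota\Omega) + \mathcal{A}(\Omega \cap \iota\Omega) \leq 2\mathcal{A}(\Omega),\]
we may assume that $\Omega$ is $\iota$-invariant.

By the regularity theory for almost minimizing boundaries (see \cite{Federer}, \cite{Maggi}, \cite{Morgan}), $\partial\Omega \cap O$ is the disjoint union of a smooth hypersurface $\Sigma$ and a relatively closed set $Z$. The set $Z$ is empty if $k \leq 6$, and it has Hausdorff dimension at most $k-7$ otherwise.

Let $\nu$ be the outward unit normal of $\Omega$ along $\Sigma$. At points of $\Sigma \cap E$, the vector $\nu$ is fixed by $\iota$, so $\Sigma$ meets $E$ orthogonally. The first variation gives $H + \partial_\nu\psi = h$; in particular, $H$ is bounded. The second variation shows that the operator $\mathbb{L}$ in (\ref{jacobi}) is nonnegative on compactly supported functions, with respect to the weight $e^\psi$. As in \cite[Theorem 1]{FCS}, there is a smooth function $v > 0$ on $\Sigma$ with $\mathbb{L}v \geq 0$; on compact components we take a first eigenfunction. Adding $v \circ \iota$, we may assume that $v$ is invariant.

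\textit{Step 2: The new dataset.} If $Z \neq \emptyset$, then $\dim Z \leq k-7 < j$. So we can choose $x_0 \in \R^j \setminus x'(Z)$ with $|x_0| < \frac18$. Put $y = x' - x_0$. The set
\[Z_0 = Z \cap \{|t| \leq l''', \ |y| \leq \tfrac12\}\]
is compact. It has an invariant neighborhood $U \subset \{|y| < \frac58\}$ in $O$ on which $|y| \geq \rho$, for some $\rho \in (0,\frac12)$.

Embed a compact neighborhood of $\bar O$ isometrically in a Euclidean space. We apply Lemma \ref{factor} to $\Sigma$ and $Z_0$, with constants $2B$ and $\frac{\varepsilon}{2}$, where $B$ is large. We then replace $w$ by $w + w\circ\iota$ and $f$ by $\frac12(f + f\circ\iota)$. These invariant functions satisfy the conclusions of the lemma with constants $B$ and $\varepsilon$. If $Z_0 = \emptyset$, we take $w=f=0$. With $e^{2\varphi} = 1+w$, we define on $\Sigma$
\[\check g = e^{2\varphi} g, \qquad \check\psi = \psi + \log v - (k-2)\varphi, \qquad \check x = 2 \, (1 + \rho^{-1} f) \, y.\]
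Finally, we let $\check X = \Sigma \cap \{|t| < l''', \ |\check x| < 1\}$.

\textit{Step 3: Conditions (i)--(iii).} Condition (i) is clear. We have $|\check x| \geq 2|y|$ everywhere and $|\check x| \geq 2$ near $Z_0$. Hence $(t,\check x)$ is proper on $\check X$. Outside $\operatorname{supp} f$, we have $|d\check x_a|_{\check g} \leq 2\varepsilon$. On $\operatorname{supp} f$, we have $|d\check x_a|_{\check g} \leq C(\rho) B^{-1/2}$. This proves (ii) if $B$ is large.

To prove (iii), choose $\eta$ with support in $(-\rho,\rho)^j$. Then $\check x^*\eta = (2y)^*\eta$, and the support of this form in $E$ is disjoint from $Z$. Let $\zeta$ be a function of $x_{j+1}$ which vanishes near $-1$ and equals $1$ on $[-c,1)$. Stokes' theorem on $\Omega \cap E$ gives
\[\int_{\Sigma \cap E} \Theta \wedge (2y)^*\eta = \pm \int_E d\zeta \wedge \Theta \wedge (2y)^*\eta.\]
The right hand side is non-zero by condition (iii) for $X$.

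\textit{Step 4: Condition (iv).} In this step, $C$ denotes constants independent of $B$, and derivatives of $v$, $w$, $\varphi$, $\check\psi$ are taken on $(\Sigma,g)$. We write $\check S$ for the curvatures of $(\check g,\check\psi)$. Put $z = w + |\nabla\varphi|$. By (\ref{super}),
\[-2\Delta\varphi = -\frac{\Delta w}{1+w} + 4|\nabla\varphi|^2 \geq Bz - \varepsilon + 4|\nabla\varphi|^2.\]
Proposition \ref{slicing} and (\ref{h.bound}) now give
\begin{equation}
\label{basic}
e^{2\varphi} \check S_\infty \geq S_\infty + |\nabla \log v|^2 + |A|^2 + \tfrac12 h^2 - (k-6)|\nabla\varphi|^2 + Bz - 2\varepsilon,
\end{equation}
where $A$ is the second fundamental form of $\Sigma$.

Write $\nabla\check\psi = \nabla\log v + Y$, where $Y = \nabla^\Sigma\psi - (k-2)\nabla\varphi$. The Cauchy-Schwarz inequality gives
\begin{align*}
|\nabla\log v|^2 - \frac{|\nabla\check\psi|^2}{N-k} &\geq -\frac{|Y|^2}{N-k-1}, \\
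|\nabla\log v|^2 + \frac{|\nabla\check\psi|^2}{k+1} &\geq \frac{|Y|^2}{k+2}, \\
|A|^2 + \frac{h^2}{2} \geq \frac{(h - \partial_\nu\psi)^2}{k} + \frac{h^2}{2} &\geq \frac{(\partial_\nu\psi)^2}{k+2}.
\end{align*}
We substitute these inequalities into (\ref{basic}). Note that $\nabla\psi$ is bounded on $\bar O$, and that
\[\frac{(k-2)^2}{k+2} - (k-6) = \frac{16}{k+2} > 0.\]
The result is
\begin{align}
(1+w) \, \check S_N &\geq S_N - 2\varepsilon + Bz - C(z + z^2), \label{new.sharp} \\
(1+w) \, \check S_{-1} &\geq S_{-1} - 2\varepsilon + Bz - Cz. \label{new.relaxed}
\end{align}

The right hand sides of (\ref{sharp}) and (\ref{relaxed}) are bounded, so multiplying them by $1+w$ changes them by at most $Cz$. Also, $S_{-1}$ is bounded on $\bar O$. For large $B$, we can therefore argue at each point of $\check X$ as follows.
\begin{itemize}
\item If $z \leq 1$ and (\ref{sharp}) holds for $X$, then (\ref{new.sharp}) gives (\ref{sharp}) for $\check X$.
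\item If (\ref{relaxed}) holds for $X$, then (\ref{new.relaxed}) gives (\ref{relaxed}) for $\check X$.
\item If $z \geq 1$, then (\ref{new.relaxed}) gives (\ref{relaxed}) for $\check X$, whichever inequality holds for $X$.
\end{itemize}
In each case the conclusion holds with $4\varepsilon$ in place of $\varepsilon$. This proves (iv). \epf

\section{Proof of Theorem \ref{systolic}}
\label{sec.systolic}

\begin{lemma}
\label{3D}
If a $(3,0,\varepsilon)$-dataset exists, then a $(3,1,\varepsilon)$-dataset exists.
\end{lemma}

\pf Fix $l'' \in (b,l')$, and choose a compact smooth domain $Y$ with $\{0 \leq t \leq l''\} \subset Y \subset \{t \geq 0\}$. Then $E$ is a union of components of $\partial Y$. We extend $\Theta_1$ and $\Theta_2$ by zero to the other components.

By Poincar\'e duality, the image of $H^1(Y;\R)$ in $H^1(\partial Y;\R)$ is its own annihilator under the cup product. Since $\int_{\partial Y} \Theta_1 \wedge \Theta_2 \neq 0$, this image cannot annihilate both $\Theta_1$ and $\Theta_2$. Hence there are $a \in \{1,2\}$ and a smooth map $\vartheta: Y \to S^1$ with $\int_E \Theta_a \wedge d\vartheta \neq 0$.

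After a homotopy, $\vartheta$ is constant along the normal geodesics near $E$. It then extends by reflection to a smooth invariant map on $\{|t| < l''\}$. We lift and rescale $\vartheta$ as in the proof of Lemma \ref{start}. \epf

We now fix $\varepsilon > 0$ with $4^{n-2}\varepsilon \leq \min\{\varepsilon_0,\frac{1}{100}\}$ and start from the dataset in Lemma \ref{start}. We apply Proposition \ref{step} $n-3$ times, then Lemma \ref{3D}, and then Proposition \ref{step} once more. This produces a $(2,0,4^{n-2}\varepsilon)$-dataset, so Proposition \ref{2D} applies.

Let $N \to n$, $H_1 \to H_0$, and $\delta \to 0$. We obtain a number $d \in [0,l]$ such that
\[\sigma \, (H_0 - (n-1) F) \leq 2\pi G^{-1}, \qquad F = \tanh\frac{nd}{2}, \quad G = \Big( \cosh\frac{nd}{2} \Big)^{\frac{2(n-1)}{n}}.\]
We conclude as in \cite{BH1}. Since $G^{-\frac{n}{n-1}} = 1 - F^2 < 2(1-F)$ and $\sigma > 0$, Young's inequality gives
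\[2\sigma^n (H_0 - (n-1)) < 4\pi \, \sigma^{n-1} G^{-1} - (n-1) \, \sigma^n G^{-\frac{n}{n-1}} \leq \Big( \frac{4\pi}{n} \Big)^n.\]
This proves Theorem \ref{systolic}.

\section{The lower bound for the mass}
\label{sec.mass}

From now on, $(M,g)$ satisfies the hypotheses of Theorem \ref{main}. We may assume that $\tau < n$. We write
\[e = g - \bar g, \qquad \cR(g) = R_g + n(n-1), \qquad \mu_0 = \Big( \frac{4\pi}{n\sigma} \Big)^n, \qquad c_n = \frac{4(n-1)}{n-2}.\]
We extend $r$ to a positive smooth function with $r \leq r_0$ outside $\cE$, and we put $C^{k,\alpha}_\tau = r^{-\tau} C^{k,\alpha}$.

We replace $M$ by the covering space corresponding to the image of $\pi_1(T)$. This space is complete and contains a copy of $\cE$ with the same group $\cK$. Thus we may assume that
\[\pi_1(M) = \pi_1(T)/\cK.\]
In particular, $M$ is orientable. Since $\cK$ has rank at most $2$, there is a linear diffeomorphism $\theta: T \to T^{n-1}$ whose last $n-3$ components annihilate $\cK$. These components extend to $M$.

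We next collect some standard formulas. For a function $V$ and a symmetric $(0,2)$-tensor $k$, let
\begin{align*}
L_g^*V &= D^2V - (\Delta V) \, g - V \Ric, \\
\mathbb{U}_g(V,k) &= V (\dv k - d\tr k) + (\tr k) \, dV - k(\nabla V,\cdot).
\end{align*}
If $DR_g$ denotes the linearized scalar curvature, then
\begin{equation}
\label{divergence}
\dv \mathbb{U}_g(V,k) = V \, DR_g(k) - \langle L_g^*V,k \rangle.
\end{equation}
The flux of $\mathbb{U}_{\bar g}(r,k)$ through $\{r=\rho\}$ is $F_\rho(k)$, and $L_{\bar g}^* r = 0$. Therefore
\begin{equation}
\label{tail}
F_{\rho'}(e) - F_\rho(e) = \int_{\{\rho<r<\rho'\}} r \, \big( \cR(g) - \mathcal{Q}(e) \big) \, d\vol_{\bar g},
\end{equation}
where $\mathcal{Q}(e) = O(r^{-2\tau})$ collects the terms of order at least two in $e$. Since $2\tau > n$, the function $r\mathcal{Q}(e)$ is integrable. If $\cR(g) \geq 0$, it follows that $m(g)$ exists, and that it is finite exactly when $r\cR(g)$ is integrable. We may assume that $m(g)$ is finite. By (\ref{tail}), the mass is continuous along sequences which converge in $C^2_\tau$ and for which $r\cR$ is dominated by an integrable function.

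A \emph{truncation} of $M$ is a connected closed domain $\Omega$ with smooth compact boundary, possibly empty, such that $\cE$ lies in the interior of $\Omega$ and $\Omega \setminus \cE$ has compact closure. For $0 < \beta < n$, we have
\[(-\Delta + n) \, r^{-\beta} = \big( (n-\beta)(1+\beta) + o(1) \big) \, r^{-\beta}.\]
The maximum principle and the Schauder estimates show that $-\Delta + n + f$, with Dirichlet boundary condition, is an isomorphism from $C^{2,\alpha}_\beta(\Omega)$ to $C^{0,\alpha}_\beta(\Omega)$. Here $f \in C^{0,\alpha}_\tau$ is any function with $n+f > 0$. In particular, there is a function $V$ on $\Omega$ with
\[\Delta V = nV, \qquad V - r \in C^{2,\alpha}_{\tau-1}, \qquad V|_{\partial\Omega} = 0,\]
and $V > 0$ in the interior.

Finally, let $w \in C^{2,\alpha}_\tau$ with $w > -1$, and let $\tilde g = (1+w)^{\frac{4}{n-2}} g$. With $p = \frac{n+2}{n-2}$, we have
\begin{equation}
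\label{conformal.R}
\begin{split}
(1+w)^p \, \cR(\tilde g) &= -c_n (\Delta w - nw) + (1+w) \, \cR(g) \\
&\quad + n(n-1) \big( (1+w)^p - 1 - pw \big).
\end{split}
\end{equation}
The last term is nonnegative and of order $w^2$. Moreover,
\begin{equation}
\label{conformal.m}
F_\rho(\tilde g - \bar g) = F_\rho(e) + c_n \int_{\{r=\rho\}} (w \, \partial_\nu V - V \, \partial_\nu w) + o(1).
\end{equation}

The next result is a shielding statement in the sense of Lesourd, Unger, and Yau \cite{LUY}. Its proof begins with a density argument of a standard type (compare \cite{DS}). We state it for arbitrary $g$ and $\gamma$, since it will be applied to perturbations of the given metric.

\begin{proposition}
\label{shield}
Let $\Omega$ be a truncation of $M$. Let $g$ be a metric on $\Omega$ with $\cR(g) \geq 0$ for which $\cE$ is a toroidal end, and suppose that $|d\log r|_g \leq 1 + C_*r^{-1}$ on $\cE$. Assume that $m(g) \leq -\mu \vol(T,\gamma)$ for some $\mu > \mu_0$. Then $\partial\Omega \neq \emptyset$ and
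\[\dist(\cE,\partial\Omega) \leq \frac1n \log\frac{16n}{\mu} + \log(r_0 + C_* + 1).\]
\end{proposition}

\pf Fix $\tau' \in (\frac n2,\tau)$. Let $\chi$ be a cutoff function which equals $1$ on $(0,1]$ and $0$ on $[2,\infty)$, and put $\chi_\lambda = \chi(r/\lambda)$. For large $\lambda$, let $g_\lambda$ equal $\bar g + \chi_\lambda e$ on $\cE$ and $g$ elsewhere. Then $g_\lambda \to g$ in $C^{2,\alpha}_{\tau'}$, and $f_\lambda := \cR(g_\lambda) - \chi_\lambda \cR(g) \to 0$ in $C^{0,\alpha}_{\tau'}$. We solve
\[c_n (\Delta_{g_\lambda} w - nw) = f_\lambda (1+w), \qquad w|_{\partial\Omega} = 0,\]
and put $\tilde g = (1+w)^{\frac{4}{n-2}} g_\lambda$. As $\lambda \to \infty$, we have $w \to 0$ in $C^{2,\alpha}_{\tau'}$. By (\ref{conformal.R}), $0 \leq \cR(\tilde g) \leq C\cR(g) + Cr^{-2\tau'}$. Hence $m(\tilde g) \to m(g)$. Fix $\mu'$ with $\max\{\mu_0,\frac\mu2\} < \mu' < \mu$. For large $\lambda$, we have $m(\tilde g) < -\mu' \vol(T,\gamma)$ and $|d\log r|_{\tilde g} \leq 1 + (C_*+1) r^{-1}$.

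For $r > 2\lambda$, we have $\Delta_{\bar g} w = nw$. In terms of $z = r^{-1}$, the function $y = r^n w$ satisfies
\[\partial_z^2 y + (n+2) z^{-1} \partial_z y + \Delta_\gamma y = 0.\]
So $y$ is a rotationally symmetric harmonic function on the product of $T$ with a punctured ball in $\R^{n+3}$. Since $y = o(z^{-n-1})$, the singularity is removable. Thus $w = r^{-n}(y_0 + O(r^{-2}))$, with corresponding estimates for derivatives, where $y_0 \in C^\infty(T)$. It follows that $m(\tilde g) = c_n (n+1) \int_T y_0$.

We can therefore find $f \in C^\infty(T)$ with
\[\Delta_\gamma f + \frac{c_n(n+1)}{2} \, y_0 = \frac{m(\tilde g)}{2\vol(T,\gamma)}.\]
Consider the graph $S_\rho = \{\log r = \log\rho + \rho^{2-n} f\}$. Its mean curvature with respect to $\bar g$ is $n-1 - \rho^{-n}\Delta_\gamma f + O(\rho^{2-2n})$. Its mean curvature with respect to $\tilde g$ is therefore
\[n-1 - \rho^{-n} \Big( \Delta_\gamma f + \frac{c_n(n+1)}{2} \, y_0 \Big) + o(\rho^{-n}).\]
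For large $\rho$, this is at least $H_0 := n-1 + \frac12 \mu' \rho^{-n}$.

Let $M_\rho$ be the part of $\Omega \setminus \partial\Omega$ enclosed by $S_\rho$, with the metric $\tilde g$. A closed curve in $S_\rho$ which is contractible in $M_\rho$ but not in $S_\rho$ represents a non-zero element of $\cK$. Its length is at least $(1-o(1)) \, \rho\sigma$. Since $\mu' > \mu_0$, the conclusion of Theorem \ref{systolic} fails for $M_\rho$ when $\rho$ is large.

The number $l = \log\rho + \frac1n \log\frac{16n}{\mu}$ satisfies $(n-1)\coth(\frac{nl}{2}) < H_0$ for large $\rho$. So the compactness hypothesis of Theorem \ref{systolic} must fail for this $l$. This means that $\partial\Omega \neq \emptyset$ and $\dist_{\tilde g}(S_\rho,\partial\Omega) \leq l$. On the other hand,
\[\dist_{\tilde g}(S_\rho,\partial\cE) \geq \log\rho - \log(r_0 + C_* + 1) - o(1).\]
We let $\rho \to \infty$ and then $\lambda \to \infty$. \epf

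Since $M$ is complete, either $M$ is itself a truncation, or it has truncations whose boundary is arbitrarily far from $\cE$. Hence Proposition \ref{shield} implies (\ref{mass.inequality}).

\section{Variational properties of metrics that achieve equality}
\label{sec.static}

In this section and the next, we assume that $\cK \neq 0$ and $m(g) = -\mu_0 \vol(T,\gamma)$. Note that $\mu_0 > 0$.

\begin{lemma}
\label{one.end}
The set $M \setminus \cE$ has compact closure.
\end{lemma}

\pf Otherwise, there are truncations $\Omega$ with non-empty boundary arbitrarily far from $\cE$. Let $w \in C^{2,\alpha}_\tau(\Omega)$ solve $\Delta w = nw$ with $w = 1$ on $\partial\Omega$. Green's formula and the Hopf lemma give
\[\lim_{\rho\to\infty} \int_{\{r=\rho\}} (w \, \partial_\nu V - V \, \partial_\nu w) = -\int_{\partial\Omega} \partial_\nu V > 0.\]
For small $\varepsilon > 0$, put $\tilde g = (1-\varepsilon w)^{\frac{4}{n-2}} g$. By (\ref{conformal.R}) and (\ref{conformal.m}), we have $\cR(\tilde g) \geq 0$ and $m(\tilde g) < m(g)$. We apply Proposition \ref{shield} to $\tilde g$ and let $\varepsilon \to 0$. This bounds $\dist(\cE,\partial\Omega)$ independently of $\Omega$, which is a contradiction. \epf

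Lemma \ref{one.end} shows that the covering introduced in Section \ref{sec.mass} has a single sheet. Indeed, any further component of the preimage of $\cE$ would be a closed, non-compact subset of $M \setminus \cE$. So $M$ is the original manifold. From now on, we take $\Omega = M$, and we write $V = r(1+v)$ with $v \in C^{2,\alpha}_\tau$.

\begin{lemma}
We have $\cR(g) = 0$.
\end{lemma}

\pf Solve $c_n(\Delta w - nw) = (1+w)\cR(g)$ with $w \in C^{2,\alpha}_\tau$. The maximum principle gives $1+w > 0$. By (\ref{conformal.R}), the metric $\tilde g = (1+w)^{\frac{4}{n-2}}g$ has $\cR(\tilde g) \geq 0$. By (\ref{conformal.m}) and Green's formula,
\[m(\tilde g) = m(g) - \int_M V (1+w) \, \cR(g).\]
Since (\ref{mass.inequality}) holds for $\tilde g$, we must have $\cR(g) = 0$. \epf

Let $\xi$ be a parallel unit one-form on $(T,\gamma)$ whose periods vanish on $\cK$. We write $\xi^\sharp$ for its dual with respect to $\gamma$, and we put $e_{\xi\xi} = r^{-2} e(\xi^\sharp,\xi^\sharp)$.

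\begin{proposition}
\label{static}
We have $D^2V = V(\Ric + ng)$. Moreover, for each $\xi$ as above,
\begin{equation}
\label{flux}
\lim_{\rho\to\infty} \rho^n \int_{\{\rho\} \times T} r\partial_r \Big( v - \frac12 e_{\xi\xi} \Big) \, d\vol_\gamma = 0.
\end{equation}
\end{proposition}

\pf Let $h$ be a smooth symmetric $(0,2)$-tensor on $M$ which equals $a \, r^2 \xi \otimes \xi$ near infinity, where $a \in \{0,1\}$. For small $|s|$, put
\[g_s = g + sh, \qquad \gamma_s = \gamma + sa \, \xi\otimes\xi, \qquad \bar g_s = r^{-2}dr^2 + r^2\gamma_s.\]
Then $g_s - \bar g_s = e$ near infinity. The elements of $\cK$ have the same lengths for $\gamma_s$ as for $\gamma$, so $\mu_0$ does not change.

The map $s \mapsto \cR(g_s)$ is a smooth curve in $C^{0,\alpha}_\tau$ which vanishes at $s=0$. Let $w_s \in C^{2,\alpha}_\tau$ solve $c_n(\Delta_{g_s} w_s - nw_s) = (1+w_s)\cR(g_s)$. Then $w_s$ depends smoothly on $s$, and $w_0 = 0$. By (\ref{conformal.R}), the metric $\tilde g_s = (1+w_s)^{\frac{4}{n-2}} g_s$ satisfies
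\begin{equation}
\label{second.order}
0 \leq \cR(\tilde g_s) \leq Cs^2 r^{-2\tau}.
\end{equation}
By (\ref{mass.inequality}), the function $m(\tilde g_s) + \mu_0\vol(T,\gamma_s)$ has a minimum at $s=0$.

Let $F^s_\rho$ denote the functional $F_\rho$ defined with $\gamma_s$. By (\ref{tail}) and (\ref{second.order}), the difference $m(\tilde g_s) - F^s_\rho(\tilde g_s - \bar g_s)$ deviates from its value at $s=0$ by at most $C|s|\rho^{n-2\tau}$. Therefore
\[\frac{d}{ds} \Big( F^s_\rho(\tilde g_s - \bar g_s) + \mu_0\vol(T,\gamma_s) \Big) \Big|_{s=0} \to 0 \quad \text{as } \rho\to\infty.\]
Write $\frac{d}{ds}\tilde g_s|_{s=0} = h + k$, where $k \in C^{2,\alpha}_\tau$ is a function times $g$. The derivative above equals
\[F_\rho(k) + a\rho^n \int_T r\partial_r e_{\xi\xi} + \frac a2 \big( F_\rho(e) + \mu_0\vol(T,\gamma) \big).\]
The last term tends to $0$. Hence
\begin{equation}
\label{first.variation}
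F_\rho(k) + a\rho^n \int_T r\partial_r e_{\xi\xi} \to 0.
\end{equation}

By (\ref{second.order}), $DR_g(h+k) = 0$. Since $\Delta V = nV$ and $\cR(g)=0$, the tensor $L_g^*V$ is trace-free. The flux of $\mathbb{U}_g(V,k)$ through $\{r=\rho\}$ is $F_\rho(k) + o(1)$. Thus (\ref{divergence}) and (\ref{first.variation}) give
\begin{equation}
\label{balance}
\int_{\{r=\rho\}} \mathbb{U}_g(V,h)(\nu) - a\rho^n \int_T r\partial_r e_{\xi\xi} + \int_{\{r\leq\rho\}} \langle L_g^*V,h \rangle \to 0.
\end{equation}
Taking $a = 0$ and $h$ arbitrary, we obtain $L_g^*V = 0$. This is the first assertion.

Now let $a = 1$. The first integral in (\ref{balance}) vanishes when $(g,V) = (\bar g,r)$. Terms of order at least two in $(e,v)$ contribute $O(\rho^{n-2\tau})$. The linear terms have translation-invariant coefficients, so they depend only on the averages of $e$ and $v$ over $T$. By the symmetry $-\mathrm{id}$ of $T$, they do not involve the mixed components of $e$. We may therefore compute as if $e$ and $v$ were constant along $T$ and $e$ had no mixed components.

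In that situation, let $A$ be the second fundamental form of $\{r=\rho\}$. Then $(\dv h)(\nu) = -\langle A,h \rangle$. To first order,
\begin{align*}
V^{-1} \, \mathbb{U}_g(V,h)(\nu) &= -\langle A,h \rangle - \partial_\nu \tr h + (\tr h) \, \partial_\nu \log V \\
&= -\tfrac12 \, r\partial_r e_{\xi\xi} + r\partial_r e_{\xi\xi} + r\partial_r v.
\end{align*}
Substituting this into (\ref{balance}) gives (\ref{flux}). \epf

\section{Proof of the rigidity statement in Theorem \ref{main}}
\label{sec.rigidity}

\begin{proposition}
\label{parallel.form}
For each $\xi$ as above, there is a one-form $\beta$ on $M$ which is parallel with respect to $V^{-2}g$ and satisfies $\langle \beta,dV \rangle = 0$. Near infinity, $\beta = \xi + du$ with $u \in C^{2,\alpha}_{\tau+1}$.
\end{proposition}

\pf Since $\pi_1(M) = \pi_1(T)/\cK$, the form $\xi$ extends from a neighborhood of infinity to a closed one-form on $M$. We look for $\beta = \xi + du$ with
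\begin{equation}
\label{beta.equation}
\dv(V^3\beta) = 0.
\end{equation}
This equation reads $\mathcal{L}u = -V^{-3}\dv(V^3\xi)$, where $\mathcal{L} = \Delta + 3\langle \nabla\log V,\nabla\,\cdot\, \rangle$. The right hand side lies in $C^{0,\alpha}_{\tau+1}$. We have
\[\mathcal{L}V^{-2} = -2nV^{-2}, \qquad \mathcal{L}r^{-\tau-1} = -\big( (\tau+1)(n+1-\tau) + o(1) \big) \, r^{-\tau-1}.\]
We solve the Dirichlet problem on an exhaustion of $M$, using $V^{-2}$ as a global barrier and $r^{-\tau-1}$ as a barrier near infinity. In the limit, we obtain a solution $u \in C^{2,\alpha}_{\tau+1}$.

Let $\varphi = V|\beta|$. On $\{\varphi > 0\}$, let $\nu$ be the unit normal to the foliation $\ker\beta$, and let $A$ be the second fundamental form of its leaves. By Proposition \ref{bochner}, the vector field $W = V\nabla\varphi + 2\varphi \, (\partial_\nu V) \, \nu$ satisfies
\begin{equation}
\label{div.W}
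\dv W = V\varphi \, \big( |A|^2 + |\nabla^{\rm tan}\log\varphi|^2 \big).
\end{equation}

Near infinity, we have
\[\varphi = 1 + v - \tfrac12 e_{\xi\xi} + \xi^\sharp(u) + O(r^{-2\tau})\]
in the $C^1$-sense. The term $\xi^\sharp(u)$ has mean zero on each torus. Moreover, $\partial_\nu V = O(r^{1-\tau})$, and the radial component of $\nu$ is $O(r^{-\tau})$. So the second term in $W$ contributes $O(\rho^{n-2\tau})$ to the flux through $\{r=\rho\}$. By (\ref{flux}), the flux of $W$ tends to $0$.

To handle the zeros of $\varphi$, let $\zeta$ be a cutoff function with $\zeta = 0$ on $[0,\varepsilon]$, $\zeta = 1$ on $[2\varepsilon,\infty)$, and $0 \leq \zeta' \leq \frac2\varepsilon$. Since $\langle \nabla\varphi,W \rangle \geq -V^{-1}|\nabla V|^2\varphi^2$, we obtain
\[\int_{\{r\leq\rho\}} \zeta(\varphi) \dv W \leq \int_{\{r=\rho\}} \Big\langle W,\frac{\nabla r}{|\nabla r|} \Big\rangle + C(\rho) \, \varepsilon.\]
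We let $\varepsilon \to 0$ and then $\rho \to \infty$. By (\ref{div.W}), the leaves are totally geodesic on $\{\varphi > 0\}$, and $\varphi$ is constant along each leaf.

Near infinity, the vector field $r\partial_r - \beta(r\partial_r) \, \beta(\xi^\sharp)^{-1} \xi^\sharp$ is tangent to the leaves, and $r \to \infty$ along its flow. Since $\varphi \to 1$ at infinity, it follows that $\varphi = 1$ outside a compact set.

By Proposition \ref{static}, the metric $g + V^2 ds^2$ on $M \times \R$ is Einstein. It is therefore real analytic in geodesic normal coordinates \cite[Theorem 5.2]{DK}. As $M \times \{0\}$ is totally geodesic, $g$ is analytic. By elliptic regularity, so are $V$ and $\beta$. Thus $\varphi^2 = 1$ on all of $M$.

Equation (\ref{beta.equation}) now reads $\dv(V^2\nu) = 0$. Since $A = 0$, this gives $\partial_\nu V = 0$. Hence the leaves are also totally geodesic for $V^{-2}g$. In that metric, $\beta$ is closed and has unit length, so it is parallel. \epf

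We can now finish the proof. Let $j = n-1-\operatorname{rank}\cK$, and let $\xi_1,\dots,\xi_j$ be an orthonormal basis of the parallel one-forms on $T$ whose periods vanish on $\cK$. The corresponding forms $\beta_1,\dots,\beta_j$ are parallel for $V^{-2}g$. By their asymptotics, they are orthonormal in that metric. Their dual vector fields commute and preserve both $V^{-2}g$ and $V$. So they are Killing fields of the complete metric $g$, and hence complete.

On the universal cover $\widetilde M$, we write $\beta_a = dx_a$ and $B = \{x = 0\}$. The flows of these vector fields give an isometry
\[(\widetilde M,g) \cong (B \times \R^j, \; g_B + V^2 |dx|^2),\]
where $V$ is a function on $B$. The manifold $B$ is complete and simply connected, and it has dimension $1 + \operatorname{rank}\cK$.

The group $\pi_1(M) = \pi_1(T)/\cK$ acts on $\R^j$ by a lattice of translations, with finite kernel. By Lemma \ref{one.end}, $B \cap \{r \leq r_1\}$ is compact for each $r_1$. For large $r_1$, the preimage of $\{r \geq r_1\}$ in $\widetilde M$ is $[r_1,\infty) \times \R^{n-1}/\cK$. By the asymptotics of the $\beta_a$, the part of $B$ in this set is a graph over $[r_1,\infty) \times (\cK\otimes\R)/\cK$. Thus $B$ is the interior of a compact, simply connected manifold whose boundary is a torus of dimension $\operatorname{rank}\cK$. A compact oriented three-manifold bounded by a torus has positive first Betti number. Hence $\operatorname{rank}\cK = 1$, $B$ is a surface, and $V$ is a proper function on $B$.

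Let $K$ be the Gaussian curvature of $B$. Along $B$, the Ricci tensor of $g$ is $Kg_B - (n-2)V^{-1}D_B^2V$. Proposition \ref{static} therefore shows that $D_B^2V$ is a multiple of $g_B$. Combining this with $\Delta V = nV$, we find
\begin{equation}
\label{hessian}
D_B^2 V = \frac12 \Big( nV - (n-2) \, \frac{|\nabla V|^2}{V} \Big) \, g_B.
\end{equation}
Let $o \in B$ be a point where $V$ attains its minimum $V_0$. By (\ref{hessian}), $\nabla V$ is tangent to every geodesic issuing from $o$. Along such a geodesic, (\ref{hessian}) becomes an ODE for $V$, with solution $V = V_0 \Upsilon(s)$. Since $\Upsilon$ is strictly increasing, all these geodesics are minimizing, and $\exp_o$ is a diffeomorphism.

Write $g_B = ds^2 + J^2 d\phi^2$. Then (\ref{hessian}) gives $\partial_s \log J = \Upsilon''/\Upsilon'$, so
\[J = \frac{\Upsilon'(s)}{\Upsilon''(0)} = \frac2n \, \Upsilon \tanh\frac{ns}{2}.\]
After rescaling $x$ by $V_0$, we conclude that $(\widetilde M,g)$ is isometric to $(\R^2\times\R^{n-2},g_{\rm HM})$.

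Each deck transformation preserves $V$, the forms $dx_a$, and the orientation. So it is the product of a rotation of $B$ about $o$ and a translation of $\R^{n-2}$. If the translation is trivial, the transformation has a fixed point and is the identity. Hence $\pi_1(M)$ maps isomorphically onto a lattice in $\R^{n-2}$. This proves Theorem \ref{main}.

\appendix

\section{Two pointwise identities}

Let $\Sigma$ be a two-sided hypersurface of dimension $k$ in $(X,g)$, with unit normal $\nu$, second fundamental form $A$, and mean curvature $H$. Let $\psi$ and $h$ be functions on $X$. The linearization of $H + \partial_\nu\psi - h$ under normal variations is
\begin{equation}
\label{jacobi}
\mathbb{L}v = -\Delta_\Sigma v - \langle \nabla^\Sigma\psi,\nabla^\Sigma v \rangle - \big( \Ric(\nu,\nu) + |A|^2 - D^2\psi(\nu,\nu) + \partial_\nu h \big) \, v.
\end{equation}
The first identity combines the Schoen-Yau rearrangement with a conformal change, as in \cite{BW}.

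\begin{proposition}
\label{slicing}
Suppose that $H + \partial_\nu\psi = h$ on $\Sigma$. Let $v > 0$ and $\varphi$ be functions on $\Sigma$, and put $\check g = e^{2\varphi} g|_\Sigma$ and $\check\psi = \psi + \log v - (k-2)\varphi$. Then
\begin{align*}
e^{2\varphi} S_\infty(\check g,\check\psi) &= S_\infty(g,\psi) + 2v^{-1}\mathbb{L}v + |\nabla^\Sigma\log v|^2 + |A|^2 + h^2 + 2\partial_\nu h \\
&\quad - 2\Delta_\Sigma\varphi - (k-2)|\nabla^\Sigma\varphi|^2.
\end{align*}
\end{proposition}

\pf For $\varphi = 0$, we substitute
\begin{align*}
2\Ric(\nu,\nu) + 2|A|^2 &= R - R_\Sigma + |A|^2 + H^2, \\
D^2\psi(\nu,\nu) &= \Delta\psi - \Delta_\Sigma\psi - H\partial_\nu\psi
\end{align*}
into (\ref{jacobi}) and use $(H+\partial_\nu\psi)^2 = h^2$. For general $\varphi$, we use in addition
\begin{align*}
e^{2\varphi} R_{\check g} &= R_\Sigma - 2(k-1)\Delta_\Sigma\varphi - (k-1)(k-2)|\nabla^\Sigma\varphi|^2, \\
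e^{2\varphi} \Delta_{\check g}\check\psi &= \Delta_\Sigma\check\psi + (k-2)\langle \nabla^\Sigma\varphi,\nabla^\Sigma\check\psi \rangle.
\end{align*}
The terms containing $\langle \nabla^\Sigma\varphi,\nabla^\Sigma(\psi+\log v) \rangle$ cancel, and the formula follows. \epf

\begin{proposition}
\label{bochner}
Suppose that $V > 0$, $\Delta V = nV$, and $D^2V = V(\Ric + ng)$. Let $\beta$ be a closed, nowhere vanishing one-form with $\dv(V^3\beta) = 0$. Put $\varphi = V|\beta|$, and let $\nu$ be the vector field dual to $\beta/|\beta|$. Then
\[\dv \big( V\nabla\varphi + 2\varphi \, (\partial_\nu V) \, \nu \big) = V\varphi \, \big( |A|^2 + |\nabla^{\rm tan}\log\varphi|^2 \big),\]
where $A$ and $\nabla^{\rm tan}$ refer to the leaves of $\ker\beta$.
\end{proposition}

\pf Put $a = \nabla^{\rm tan}\log V$, $a_\nu = \partial_\nu\log V$, and $Z = \nabla^{\rm tan}\log\varphi$. Since $\beta$ is closed, $D_\nu\nu = \nabla^{\rm tan}\log|\beta| = Z - a$. The equation $\dv(V^2\varphi\nu) = 0$ says that
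\begin{equation}
\label{H.equation}
H + 2a_\nu + \partial_\nu\log\varphi = 0,
\end{equation}
where $H = \dv\nu$. So the vector field in question equals $V\varphi \, (Z - H\nu)$.

Commuting derivatives gives
\[\dv(D_\nu\nu - H\nu) = \Ric(\nu,\nu) + |A|^2 - H^2.\]
On each leaf $\Sigma$, the equations for $V$ give $V^{-1}\Delta_\Sigma V = -\Ric(\nu,\nu) - Ha_\nu$. Therefore
\[\dv a = \dv_\Sigma a - \langle a,D_\nu\nu \rangle = -\Ric(\nu,\nu) - Ha_\nu - \langle a,Z \rangle.\]
Adding the last two formulas, we obtain
\[\dv(Z - H\nu) = |A|^2 - H^2 - Ha_\nu - \langle a,Z \rangle.\]
On the other hand,
\[\langle \nabla\log(V\varphi),Z - H\nu \rangle = \langle a,Z \rangle + |Z|^2 - H(a_\nu + \partial_\nu\log\varphi).\]
By (\ref{H.equation}), the sum of these two expressions is $|A|^2 + |Z|^2$. \epf

\end{document}
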